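\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\N}{{\mathfrak n}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Lower bounds for gap series on curves.
\\ A proof of Macintyre's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1952 Macintyre conjectured that a non-constant entire function
$\sum a_kz^{n_k}$ with $\sum 1/n_k<\infty$ is unbounded on every curve
going to infinity. We prove this conjecture. It follows from a
Remez-type inequality for exponential sums on an arbitrary continuum,
in which the number of terms is replaced by an analogue of the Bang
degree. No regularity is required of the continuum or of the
distribution of the exponents.

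The same inequality gives the non-spanning half of M\"untz's theorem on
all arcs, uniformly with respect to the arc. We also show that the
condition $\sum 1/n_k<\infty$ places a power series in the unit disc in
the MacLane class, and forces all Fatou components of a transcendental
entire function to be bounded.

The proofs use the Laplace transform and standard estimates of harmonic
measure.
\end{abstract}

\bigskip
\centerline{\sc \S1. Motivation and results}

\bigskip
A polynomial $P$ of degree $d$ cannot be too small along a curve. If
$\gamma$ is a continuum in the unit disc $\mathbb D$, then its capacity
is at least $\frac14\diam\gamma$, and the Bernstein--Walsh lemma gives
$$
\|P\|_{\mathbb D}\le\left(\frac{8}{\diam\gamma}\right)^d\|P\|_\gamma\,.
\eqno(1.1)
$$
We write $\|f\|_K=\sup_K|f|$ and $M_f(r)=\max_{|z|=r}|f(z)|$, and a
continuum always has more than one point. The shape of $\gamma$ plays no
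role in (1.1).

On a line, the degree can be replaced by much smaller quantities. In the
Tur\'an--Nazarov lemma \cite{Nazarov} it is replaced by the number of
terms. For Denjoy--Carleman classes, Nazarov, Sodin and Volberg
\cite{NSV}, developing the approach of Bang \cite{Bang}, proved a Remez
inequality governed by what they called the Bang degree. This index is
found by comparing a section of the series $\sum M_{j-1}/M_j$ with the
length of the interval. Gap series
$$
f(z)=a_0+\sum_{k\ge1}a_kz^{n_k},\qquad 0<n_1<n_2<\dots,
\eqno(1.2)
$$
form another classical family with a strong uniqueness property. Their
behaviour on a ray is governed by the Fej\'er condition
$$
\sum_k\frac1{n_k}<\infty\,;
\eqno(1.3)
$$
see Schwartz \cite{Schwartz}, and Borwein and Erd\'elyi \cite{BE} for
the corresponding Remez inequality.

Curves are harder. P\'olya \cite{Polya} showed that a non-constant entire
function (1.2) of finite order with $n_k/k\to\infty$ is unbounded on
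every path to infinity. Macintyre \cite{Macintyre} showed that, with no
restriction on the growth, (1.3) is necessary and sufficient for all
non-constant entire functions (1.2) to be unbounded on the positive ray.
He conjectured that (1.3) suffices for every path.

In this paper we prove the conjecture by showing that the whole continuum
$\gamma$, however wild, controls a gap series through an index of Bang's
type. It is natural to work with exponential sums
$$
F(s)=\sum_k a_ke^{\lambda_ks},\qquad |\lambda_1|\le|\lambda_2|\le\dots,
\eqno(1.4)
$$
with finitely many terms and distinct exponents.

\medskip\par\noindent{\bf Definition.} The {\em Bang degree} $\N(\ell)$
of the exponents $\{\lambda_k\}$ at the scale $\ell>0$ is the least
integer $n\ge0$ such that
$$
\sum_{k>n}\frac1{|\lambda_k|}\le\ell\qquad\qquad(1/0=+\infty).
$$

\medskip
The Bang degree never exceeds the number of terms. It stays bounded when
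the exponents are drawn from a fixed sequence with
$\sum_{\lambda_k\neq 0}1/|\lambda_k|<\infty$. For $0<\sigma<\pi/2$ put
$$
\Gamma_\sigma=\{w:\ |\arg(-w)|\le\sigma\}\cup\{0\}\,.
$$
This is a closed sector opening to the left.

\medskip\par\noindent{\bf Theorem A. }{\em Let $\beta\ge0$, $\sigma>0$,
$\beta+\sigma<\pi/2$. There are positive constants $c,C$, depending only
on $\beta$ and $\sigma$, with the following property. Let $F$ be a sum
(1.4) whose non-zero exponents satisfy $|\arg\lambda_k|\le\beta$. Let
$\gamma$ be a continuum of diameter $\ell$, and let $s_0\in\gamma$. Then
$$
|F(s)|\le C\exp\left(C\,\N(c\ell)\,\frac{|s-s_0|}{\ell}\right)
\|F\|_\gamma\,,\qquad s\in s_0-C\ell+\Gamma_\sigma\,.
\eqno(1.5)
$$
}

\medskip
The substitution $z=e^s$ turns this into a version of (1.1) with no
degree in it.

\medskip\par\noindent{\bf Theorem B. }{\em Suppose that (1.3) holds and
$0<\varepsilon<1$. There is a constant $C$, depending only on $\{n_k\}$
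and $\varepsilon$, such that
$$
M_f(e^{-\varepsilon}r)\le C\,\|f\|_\gamma
\eqno(1.6)
$$
for every series (1.2) and every continuum $\gamma$ in its open disc of
convergence with $r=\min_\gamma|z|>0$ and $\diam\gamma\ge\varepsilon r$.

In particular, a non-constant entire function (1.2) satisfying (1.3) is
unbounded on every path going to infinity.}

\medskip
By Macintyre's examples, condition (1.3) cannot be weakened.

The conjecture was known under additional hypotheses. K\"ovari
\cite{Kovari} proved it for $n_k>k(\log k)^{2+\varepsilon}$, and Pavlov
\cite{Pavlov} for sequences with (1.3) and increasing $n_k/k$. Korevaar
and Dixon \cite{KD} covered both cases by an interpolation condition,
which was analysed by Berndtsson \cite{Berndtsson}. They also related the
conjecture to M\"untz approximation on arcs; see \cite{DK} and
\cite{Korevaar}. Gaisin \cite{Gaisin} found the exact condition for the
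finer property that $\log|f|\sim\log M_f$ along a sequence on each path.
It involves the condensation of the exponents as well as (1.3). All the
results for arbitrary curves that we know of restrict either the
condensation of $\{n_k\}$ or the regularity of its distribution.
Condition (1.3) restricts neither. For instance, it allows the union of
the blocks of consecutive integers
$$
N_j\le n\le N_j+\frac{N_j}{j\log^2j}\,,\qquad N_j=2^{2^j},\quad j\ge2 .
$$

Here is the idea of the proof. Suppose that $|F|\le1$ on $\gamma$. We
push a narrow sector against $\gamma$ from the left until both its edges
touch $\gamma$. If $|F|$ is large in the sector, we find nearby a second
such sector where the maximum of $\log|F|$ is at least twice as large.
The lengths of these steps add up to at most a constant times
$\sum1/|\lambda_k|$. So the sectors never get past $\gamma$, which is
absurd. This kind of iteration goes back to Domar \cite{Domar}, and the
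count of lengths is close to Bang's count of level crossings. The use of
the Laplace transform together with a Blaschke product is classical in
the theory of M\"untz sums \cite{Schwartz}. The main new step is
Lemma~2.2. It shows that a long step is needed only when it carries
$\log|F|$ up to a level at which the exponents are dense enough to pay
for it. This is why no regularity of the exponents is needed.

We do not know whether some form of Theorem~A holds for exponents that
are not confined to a sector, and we have made no attempt to find good
constants.

\bigskip\centerline{\sc \S2. The fundamental lemma}

\bigskip
In \S\S2--3 we fix $\beta\ge0$ and $\theta>0$ with $\beta+2\theta<\pi/2$,
and write $\Gamma=\Gamma_\theta$. The function $F\not\equiv0$ is a sum
(1.4) with {\em non-zero} exponents, $|\arg\lambda_k|\le\beta$. Unless
stated otherwise, $c$ and $C$ are positive constants that depend only on
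$\beta$ and $\theta$. We denote by $D(v,d)$ the open disc with centre $v$
and radius $d$, and put
$$
u=\log|F|,\qquad B(v)=\max_{v+\Gamma}u,\qquad
\s=\sum_k\frac1{|\lambda_k|}\,.
$$
Since $F$ tends to zero at infinity in $v+\Gamma$, the maximum $B(v)$ is
attained on the boundary of this sector.

Let
$$
\alpha=\frac{\pi-\theta}2,\qquad p=\frac{\pi}{2\alpha}\in(1,2),\qquad
S=\{\mu:\ |\arg\mu|<\alpha\},
$$
and
$$
\omega(r)=\sum_k\log\left(1+\frac{r^p}{|\lambda_k|^p}\right).
$$
The function $\omega$ increases continuously from $0$ to $\infty$.
Because $1<p<2$,
$$
\omega(xr)\le x^2\omega(r)\quad(x\ge1),\qquad
\int_0^\infty\frac{d\omega(r)}r\le C\s,\qquad \omega(r)\le C\s r\,.
\eqno(2.1)
$$

We shall study $F$ through the rational function
$$
\Phi(\mu)=\sum_k\frac{a_k\mu}{\mu-\lambda_k}\,.
$$
The residues of $\Phi(\mu)e^{s\mu}/\mu$ are the terms of $F(s)$. In the
other direction, if $\mu\notin S$ and $\im\mu\ge0$, then
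$$
\Phi(\mu)=-\mu e^{i\theta}\int_0^\infty F(-xe^{i\theta})
\exp(\mu xe^{i\theta})\,dx\,,
$$
and here $\re(\mu e^{i\theta})\le-c_0|\mu|$ with $c_0=\sin(\theta/2)$. For
$\im\mu\le0$ we replace $\theta$ by $-\theta$. Consequently, if $u\le B$
in $\Gamma$ and $u\le B'$ in $\Gamma\cap D(0,\rho)$, then
$$
|\Phi(\mu)|\le\frac1{c_0}\min\left\{e^B,\ e^{B'}+e^{B-c_0\rho|\mu|}\right\},
\qquad\mu\notin S.
\eqno(2.2)
$$
The poles of $\Phi$ are removed by the Blaschke product of the sector $S$,
$$
b(\mu)=\prod_k\frac{\mu^p-\lambda_k^p}{\mu^p+\overline{\lambda_k^p}}\,.
$$
The function $\Phi b$ is bounded and analytic in $S$, and $|b|=1$ on
$\partial S$. Hence
$$
|\Phi|\le M\ \hbox{ outside }S\qquad\Longrightarrow\qquad
|\Phi b|\le M\ \hbox{ in }S.
\eqno(2.3)
$$

\medskip\par\noindent{\bf Lemma 2.1. }{\em {\rm(i)} If $\mu\in S$ and
$|\arg\mu-\arg\lambda_k|\ge\eta>0$ for all $k$, then
$|b(\mu)|\ge e^{-C_\eta\omega(|\mu|)}$.

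{\rm(ii)} Every interval $[N,2N]$ contains a number $N'$ such that
$|b|\ge e^{-C\omega(N)}$ on the arc $S\cap\{|\mu|=N'\}$.}

\medskip\par\noindent{\em Proof:} Put $x=|\mu/\lambda_k|^p$. The modulus
of the $k$-th factor of $b$ is at least $|1-x|/(1+x)$. Under the
assumption of (i) it is also at least $c_\eta>0$. So its logarithm is at
least $-C_\eta\min(1,x)\ge-2C_\eta\log(1+x)$, which gives (i).

The mean of $\log\frac{1+x}{|1-x|}$ over $N\le|\mu|\le2N$, taken with
respect to $d|\mu|/|\mu|$, is at most $C\min(1,|N/\lambda_k|^p)$. Summing
over $k$, we get (ii). \hfill$\Box$

\medskip
Next, we attach a length to each level $t>0$ of the function $u$. Let
$A\ge1$ be a large constant, and define $r(t)$ and $\delta(t)$ by
$$
A\,\omega(r(t))=t,\qquad \delta(t)=\frac{t}{r(t)}\,.
$$
For every finite or infinite sequence of positive levels,
$$
L_{j+1}\ge2L_j\ \hbox{ for all }j\qquad\Longrightarrow\qquad
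\sum_j\delta(L_j)\le CA\s\,.
\eqno(2.4)
$$
Indeed, put $r_j=r(L_j)$ for $j\ge0$, and $r_{-1}=0$. Then
$\omega(r_j)\le2(\omega(r_j)-\omega(r_{j-1}))$, whence
$\delta(L_j)\le2A\int_{r_{j-1}}^{r_j}d\omega(r)/r$, and (2.1) applies.

The following lemma says that if $F$ is noticeably below its maximum near
the vertex of a sector, then it is much larger somewhere just outside the
sector.

\medskip\par\noindent{\bf Lemma 2.2. }{\em Let $0<\kappa\le\frac12$. One
can choose $A,K,B_0\ge1$, depending only on $\beta,\theta,\kappa$, so
that the following holds. Suppose that $B=B(v)\ge B_0$ and
$$
u\le(1-\kappa)B\qquad\hbox{in }\ (v+\Gamma)\cap D(v,K\delta(B)).
\eqno(2.5)
$$
Then there are a number $L\ge B$ and a path in
$D(v,2K\delta(L))\cap\{u>0\}$ which starts in $v+\Gamma$ and ends at a
point where $u\ge2L$.}

\medskip\par\noindent{\em Proof:} A translation changes only the
coefficients of $F$, so we take $v=0$. In this proof $c$ and $C$ may
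depend on $\kappa$, but not on $A$, $K$ or $B_0$. Put $\rho=\delta(B)$ and
$r_0=r(B)=B/\rho$.

\medskip\par\noindent{\em Step 1. We claim that, for large $A$ and $B_0$,}
$$
|\Phi(\mu)|\le e^{(1-0.8\kappa)B},\qquad\mu\notin S.
\eqno(2.6)
$$
Let $R=r_0/c_0$. By (2.2) and (2.5), outside $S$ we have $|\Phi|\le Ce^B$
everywhere, and $|\Phi|\le Ce^{(1-\kappa)B}$ for $|\mu|\ge R$. There is a
constant $T=T(\theta)\ge1$ such that the harmonic measure of
$\partial S\cap D(0,R)$ in $S$ is at most $0.1$ at all points with
$|\mu|\ge TR$. At these points the two-constants theorem gives
$|\Phi b|\le Ce^{(1-0.9\kappa)B}$. By Lemma~2.1(ii), there is
$R'\in[TR,2TR]$ such that
$$
|\Phi(\mu)|\le C\exp\big((1-0.9\kappa)B+C\omega(R')\big),\qquad|\mu|=R'.
$$

Let $b_1$ be the Blaschke product of the disc $D(0,R')$ whose zeros are
the exponents lying in this disc. Then $\Phi b_1$ obeys the last bound in
the whole disc. If $\mu\notin S$, then $|\mu-\lambda_k|\ge c|\lambda_k|$.
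For such $\mu$ in the disc,
$$
\log\frac1{|b_1(\mu)|}\le\sum_{|\lambda_k|<R'}\log\frac{2R'}{c|\lambda_k|}
\le C\omega(R').
$$
By (2.1), $\omega(R')\le C\omega(r_0)=CB/A$. Thus
$|\Phi|\le C\exp((1-0.9\kappa)B+CB/A)$ everywhere outside $S$, and (2.6)
follows.

\medskip\par\noindent{\em Step 2. The choice of $L$.}
Take $z\in\partial\Gamma$ with $u(z)=B$, and put $d=|z|$. By (2.5),
$d\ge K\rho$, so $A\omega(r_0)=r_0\rho\le r_0d/K$. Let
$$
N=\inf\{r\ge r_0:\ A\omega(r)\ge rd/K\},
$$
with $N=\infty$ if there is no such $r$. Then $Nd\ge KB$. Using (2.1) for
$N\le r\le2N$, we have
$$
A\omega(r)\le4\,(B+rd/K),\qquad0<r\le2N.
\eqno(2.7)
$$
If $N<\infty$, then $A\omega(N)=Nd/K$ by continuity. In this case we put
$L=A\omega(N)$, so that
$$
L\ge B,\qquad Nd=KL,\qquad d=K\delta(L).
\eqno(2.8)
$$
We then choose $N'\in[N,2N]$ by Lemma~2.1(ii). If $N=\infty$, we take
$N'=\infty$. Split $F=P+H$, where $P$ consists of the terms with
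$|\lambda_k|<N'$.

\medskip\par\noindent{\em Step 3. We claim that, for large $A$ and $B_0$
and every $K\ge1$,}
$$
|P(s)|\le\tfrac12\,e^{(1-\kappa/2)B},\qquad s\in\Gamma,\quad|s|\ge d/4.
\eqno(2.9)
$$
Let $\alpha'=\pi/2-2\theta>\beta$. Note that $1/|s|\le4/d<N$. We have
$$
P(s)=\frac1{2\pi i}\int\Phi(\mu)e^{s\mu}\,\frac{d\mu}{\mu}\,,
\eqno(2.10)
$$
where the contour is the boundary of
$D(0,1/|s|)\cup\{|\mu|<N',\ |\arg\mu|<\alpha'\}$. By (2.3), (2.6) and
Lemma~2.1, on the whole contour
$$
\log|\Phi(\mu)|\le(1-0.8\kappa)B+C\omega(|\mu|).
$$
By (2.7) and $d\le4|s|$, for large $A$ we have there
$$
C\omega(|\mu|)\le0.1\kappa B+\tfrac12|s||\mu|\sin\theta\,.
$$
On the part of the contour with $|\arg\mu|\le\alpha'$ we have
$\re(s\mu)\le-|s||\mu|\sin\theta$, and on the remaining arc $|s\mu|=1$.
Hence $|P(s)|\le Ce^{(1-0.7\kappa)B}$, which gives (2.9). We now fix $A$.

If $N=\infty$, then $P=F$, and (2.9) contradicts $u(z)=B$. Thus
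$N<\infty$, and (2.8) holds.

\medskip\par\noindent{\em Step 4. The decay of $H$ inside the sector.}
Let $s\in\Gamma_{\theta/4}$ and $|s|\ge d/4$. Then
$\re(s\mu)\le-c|s||\mu|$ in $\overline S$. So $H(s)$ is given by the
integral (2.10) over the boundary of $S\cap\{|\mu|>N'\}$. On this contour
$|\Phi|\le e^{B+C\omega(N)}\le e^{CL}$. By (2.8), for large $K$,
$$
|H(s)|\le Ce^{CL-cNd}\le e^{-cKL}.
$$
On the other hand, $|H|\le|F|+|P|\le2e^B$ in all of
$\Gamma\cap\{|s|\ge d/4\}$.

Consider the two regions
$$
\{d/4<|s|<4d,\ \ \theta/4<\pm\arg(-s)<\theta\}.
$$
In the coordinate $\log s$ they are rectangles of a fixed shape. At a
point with $d/2\le|s|\le2d$, the harmonic measure of the side adjacent to
$\Gamma_{\theta/4}$ is at least $c\dist(s,\partial\Gamma)/d$. Therefore
$$
\log|H(s)|\le B+\log2-cKL\,\frac{\dist(s,\partial\Gamma)}{d}\,,\qquad
s\in\Gamma,\quad d/2\le|s|\le2d.
$$
Put $\eta=CBd/(KL)$, with $C$ so large that $|H(s)|\le2$ at those of
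these points where $\dist(s,\partial\Gamma)\ge\eta$. Together with (2.9),
this shows that, for large $B_0$,
$$
u(s)\le(1-\kappa/2)B\qquad\hbox{if}\quad s\in\Gamma,\quad
d/2\le|s|\le2d,\quad\dist(s,\partial\Gamma)\ge\eta .
\eqno(2.11)
$$

\medskip\par\noindent{\em Step 5. The growth outside the sector.}
Let $D=D(z,\frac12d\sin\theta)$. The sector $\Gamma$ meets $D$ in a
half-disc. Let $G$ be the component of $D\cap\{u>(1-\kappa/2)B\}$ that
contains $z$. Put $\psi=u-(1-\kappa/2)B$ in $G$, and $\psi=0$ in
$D\setminus G$. This function is subharmonic and non-negative in $D$. By
(2.11), it vanishes on the part of $D$ cut off by a line at distance
$\eta$ from the centre. The harmonic measure estimate in a half-disc gives
$$
\frac{\kappa B}2=\psi(z)\le C\,\frac{\eta}{d}\,\sup_D\psi
\le\frac{CB}{KL}\,\sup_D\psi\,.
$$
(If $\eta$ is comparable to $d$ or larger, this inequality is trivial.)
Thus $\sup_Gu\ge cKL>2L$ for large $K$. A path in $G$ from $z$ to a point
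where $u\ge2L$ has the required properties, since
$D\subset D(0,2d)=D(0,2K\delta(L))$. \hfill$\Box$

\bigskip\centerline{\sc \S3. Pushing a sector against the continuum}

\bigskip
Let $\gamma$ be a continuum. We call a point $v$ {\em free} if the
interior of $v+\Gamma$ does not meet $\gamma$. A free point is
{\em tight} if both edges of $v+\Gamma$ meet $\gamma$; the vertex belongs
to both edges. The set of free points is closed, and if $v$ is free, then
so is every point of $v+\Gamma$. Put
$$
\tau=\tan\theta<1,\qquad t(s)=|\im s|-\tau\re s\,.
$$

\medskip\par\noindent{\bf Proposition 3.1. }{\em Suppose that $\gamma$
lies in the half-plane $\re s\le0$ and meets both lines $\im s=\pm h$,
where $h>0$. Suppose also that $\s\le ch$, with $c$ small enough. If $z$
is free, $\re z\le0$ and $t(z)\le h/2$, then
$$
\|F\|_{z+\Gamma}\le C\,\|F\|_\gamma\,.
$$
}

\medskip
We normalize $\|F\|_\gamma=1$, so that $u\le0$ on $\gamma$. Since
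$\gamma$ meets every horizontal line between $\im s=-h$ and $\im s=h$,
$$
\hbox{every free point $s$ with $|\im s|\le h$ has $\re s\le0$.}
\eqno(3.1)
$$
The proof needs three lemmas. The first one produces tight points.

\medskip\par\noindent{\bf Lemma 3.2. }{\em Let $z$ be free, $\re z\le0$
and $t(z)<h$. Then there is a tight point $v$ such that
$$
z\in v+\Gamma,\qquad\re v\le0,\qquad t(v)\le t(z).
$$
If, moreover, $z\notin\gamma$ and $z+\Gamma$ meets $\gamma$, then $z$
lies on a bounded component of $\partial(v+\Gamma)\setminus\gamma$.}

\medskip\par\noindent{\em Proof:} Move the vertex to the right along the
line of the upper edge, until the lower edge first meets $\gamma$. Then
move it to the right along the line of the lower edge, until the upper
edge first meets $\gamma$. Either move may have zero length. During these
moves the sector grows, the vertex stays free, and $t$ does not increase.
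Just after crossing the imaginary axis the vertex would have $|\im s|<h$,
contrary to (3.1). So both moves end in the half-plane $\re s\le0$, at a
tight point $v$.

If $z+\Gamma$ meets $\gamma$, then one of its edges does, and at most one
move is made. It is made along the line of that edge. So $z$ stays on the
boundary of the sector, and at the end this boundary contains points of
$\gamma$ on both sides of $z$. \hfill$\Box$

\medskip
The second lemma deals with the pocket enclosed between $\gamma$ and the
sector.

\medskip\par\noindent{\bf Lemma 3.3. }{\em Let $v$ be free, and let $J$ be
a bounded component of $\partial(v+\Gamma)\setminus\gamma$. Put
$B=\max(B(v),0)$.

{\rm(i)} If a path starts on $J$ and afterwards stays outside
$(v+\Gamma)\cup\gamma$, then $u\le B$ on this path.

{\rm(ii)} If $v\in J$ and the nearer end-point of $J$ is at distance $d$
from $v$, then $u\le(1-\kappa)B$ in $(v+\Gamma)\cap D(v,d/2)$. Here
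$\kappa\in(0,\frac12]$ depends only on $\theta$.}

\medskip\par\noindent{\em Proof:} Let $E$ be the complement of $v+\Gamma$.
It is a Jordan domain on the sphere, and $\gamma\subset\overline E$. The
points of $E$ adjacent to $J$ belong to a single component $\Pi$ of
$E\setminus\gamma$.

We claim that $\Pi$ is bounded and $\partial\Pi\subset\gamma\cup J$.
Otherwise $\Pi$ would contain a crosscut of $E$ from a point of $J$ to a
point of $(\partial E\cup\{\infty\})\setminus(\gamma\cup J)$. This
crosscut would separate the two end-points of $J$ in $\overline E$. That
is impossible, because they are joined by $\gamma$. By the maximum
principle $u\le B$ in $\Pi$, which proves (i).

Put $\psi=u^+$ in $\Pi\cup(v+\Gamma)$, and $\psi=0$ elsewhere. In $E$ this
function is bounded and subharmonic. Its boundary values are at most $B$
on $J$ and zero on the rest of $\partial E$. Consider the right half of
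the circle $|s-v|=d$. At its points, the harmonic measure in $E$ of the
part of the edge beyond the nearer end-point of $J$ is at least
$c=c(\theta)$, by scale invariance. Hence $\psi\le(1-c)B$ on this
half-circle.

Since $D(v,d)\cap\partial E\subset J$, the function $\psi$ is also
subharmonic in $D(v,d)$, and $\psi\le B$ there. The Poisson integral gives
$\psi\le(1-c/6)B$ in $D(v,d/2)$. \hfill$\Box$

\medskip
We fix $A$, $K$, $B_0$ by applying Lemma~2.2 with this value of $\kappa$.
From now on they are absorbed into $c$ and $C$. By (2.4),
$\delta(L)\le C\s$ for every $L$.

\medskip\par\noindent{\bf Lemma 3.4. }{\em Let $v$ be tight and
$B=B(v)\ge B_0$. Then there are a number $L\ge B$ and a path in
$D(v,C\delta(L))\setminus\gamma$ which starts in $v+\Gamma$ and ends at a
point where $u\ge2L$.}

\medskip\par\noindent{\em Proof:} A path on which $u>0$ avoids $\gamma$.
So if (2.5) holds, Lemma~2.2 does the job.

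Suppose that (2.5) fails. Put $\rho=2K\delta(B)$, and take
$z\in(v+\Gamma)\cap D(v,\rho/2)$ with $u(z)>(1-\kappa)B\ge B/2$. Then
$\gamma$ meets $D(v,\rho)$. Indeed, otherwise $v$ lies on a component $J$
of $\partial(v+\Gamma)\setminus\gamma$, which is bounded because $v$ is
tight, and Lemma~3.3(ii) applies with $d\ge\rho$.

Let $R$ be a large absolute constant. We have
$\diam\gamma\ge2h>2R\rho$ if the constant $c$ in Proposition~3.1 is small.
Hence $\gamma$ joins $D(v,\rho)$ to the exterior of $D(v,R\rho)$. Let $G$
be the component of $D(v,R\rho)\cap\{u>0\}$ containing $z$. It does not
meet $\gamma$, and $u=0$ on $\partial G\cap D(v,R\rho)$. By Beurling's
projection theorem \cite[Chapter~III]{GM}, the harmonic measure at $z$ of
the outer circle in $D(v,R\rho)\setminus\gamma$ is at most $C_1R^{-1/2}$,
with an absolute constant $C_1$. Thus
$$
B/2<u(z)\le C_1R^{-1/2}\sup_Gu\,.
$$
For $R\ge16C_1^2$ we get $\sup_Gu>2B$, and the assertion holds with $L=B$.
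\hfill$\Box$

\medskip\par\noindent{\em Proof of Proposition 3.1:}
Let $v_0$ be the tight point obtained from $z$ by Lemma~3.2. It is enough
to show that $B(v_0)<B_0$. Suppose not. We shall construct tight points
$v_j$ and levels $L_j$ such that
$$
\re v_j\le0,\qquad t(v_j)\le\frac h2+C\sum_{i<j}\delta(L_i),\qquad
L_j\ge B(v_j),\qquad B(v_{j+1})\ge2L_j\,.
$$
Then $L_{j+1}\ge2L_j$. So, by (2.4), the sums $C\sum\delta(L_i)$ that
occur below are less than $h/2$ if $\s\le ch$ with $c$ small enough.

Given $v_j$, take the level $L_j$ and the path from Lemma~3.4. Let $w$ be
the end of the path, so that $u(w)\ge2L_j$, and let $z'$ be the last free
point on the path. Then $|z'-v_j|\le C\delta(L_j)$. Since
$|\im v_j|\le t(v_j)$, both $|\im z'|$ and $t(z')$ are at most
$$
t(v_j)+C\delta(L_j)<h\,.
$$
By (3.1), $\re z'\le0$. Let $v_{j+1}$ be the tight point obtained from
$z'$ by Lemma~3.2. It remains to check that $B(v_{j+1})\ge u(w)$.

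If $w=z'$, this is clear. Otherwise $z'$ is a limit of points that are
not free, so $z'+\Gamma$ meets $\gamma$. Also $z'\notin\gamma$. By
Lemma~3.2, $z'$ lies on a bounded component of
$\partial(v_{j+1}+\Gamma)\setminus\gamma$. After $z'$ the path contains no
free points, so it stays outside $v_{j+1}+\Gamma$. Now Lemma~3.3(i) gives
$B(v_{j+1})\ge u(w)$. This completes the construction.

All the points $v_j$ lie in the triangle $\{\re s\le0,\ t(s)\le h\}$.
Hence all the sectors $v_j+\Gamma$ lie in one translate of $\Gamma$, where
$F$ is bounded. But $B(v_j)\ge2^jB_0$, a contradiction. \hfill$\Box$

\bigskip\centerline{\sc \S4. Proofs of Theorems A and B}

\bigskip\par\noindent{\bf Proof of Theorem A.} Here the constants depend
on $\beta$ and $\sigma$. We may assume that $\|F\|_\gamma=1$.

We first treat the case when there is no zero exponent and
$\s=\sum1/|\lambda_k|\le c_1\ell$, with $c_1$ small. We claim that then
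$$
|F|\le C\qquad\hbox{in }\ s_0-C\ell+\Gamma_\sigma\,.
\eqno(4.1)
$$

Take two points of $\gamma$ at distance $\ell$, and put
$\varphi=\frac12(\frac\pi2-\beta)$. After rotating the $s$-plane by the
angle $0$ or $\varphi$, their imaginary parts differ by
$2h\ge\ell\sin(\varphi/2)$. In the new coordinate the exponents satisfy
$|\arg\lambda_k|\le\beta+\varphi<\pi/2$. After a translation, the two
points lie on the lines $\im s=\pm h$, and $\gamma$ lies in the strip
$-\ell\le\re s\le0$. Choose $\theta$ with
$$
\beta+\varphi+2\theta<\pi/2,\qquad4\tan\theta\le\sin(\varphi/2).
$$
The point $v=-\ell$ is free, and $t(v)\le h/2$. By Proposition~3.1,
$|F|\le C$ in $v+\Gamma_\theta$. Note that $|v-s_0|\le3\ell$.

It remains to widen the sector. Let $\Phi$ be the rational function
associated with $w\mapsto F(v+w)$. By (2.2), (2.3), Lemma~2.1(i) and
(2.1),
$$
|\Phi(\mu)|\le Ce^{C\omega(|\mu|)}\le Ce^{C\s|\mu|}
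\eqno(4.2)
$$
on every ray whose direction is at a fixed positive distance from the
directions of the exponents. Undoing the rotation merely rotates the
$\mu$-plane. So in the original coordinate (4.2) holds for
$|\arg\mu|\ge\beta'$, where we fix $\beta<\beta'<\pi/2-\sigma$.

Let $w\in\Gamma_\sigma$ and $|w|\ge\ell$. Then $F(v+w)$ equals the
integral (2.10), with $s=w$, over the boundary of
$D(0,1/|w|)\cup\{|\arg\mu|<\beta'\}$. On the two rays
$\re(w\mu)\le-c|w||\mu|$, while $C\s\le Cc_1|w|\le\frac12c|w|$ if $c_1$ is
small. Hence $|F(v+w)|\le C$. For large $C$, the sector
$s_0-C\ell+\Gamma_\sigma$ consists of such points $v+w$. This proves
(4.1).

In the general case let $n=\N(c_1\ell/2)$. If $n=0$, we are done.
Otherwise put $a=2n/(c_1\ell)$. Since $\re\lambda_k\ge0$, we have
$|\lambda_k+a|\ge\max(|\lambda_k|,a)$ and $|\arg(\lambda_k+a)|\le\beta$.
Therefore
$$
\sum_k\frac1{|\lambda_k+a|}\le\frac na+\sum_{k>n}\frac1{|\lambda_k|}
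\le c_1\ell\,.
$$
Applying (4.1) to $e^{a(s-s_0)}F(s)$, we get
$|F(s)|\le Ce^{a\ell+a|s-s_0|}$ in $s_0-C\ell+\Gamma_\sigma$. Since
$|s-s_0|\ge\ell$ there, (1.5) follows. \hfill$\Box$

\medskip\par\noindent{\bf Proof of Theorem B.} The partial sums of (1.2)
converge uniformly on $\gamma$ and on $\{|z|\le r\}$. So we may assume
that $f$ is a polynomial. Choose $\sigma<\pi/2$ with
$\pi\cot\sigma\le\varepsilon/2$. Let $c,C$ be the constants of Theorem~A
for $\beta=0$ and this $\sigma$, and let
$\eta=\min(\varepsilon/2,\,\varepsilon/(8C))$.

Take $z_0\in\gamma$ with $|z_0|=r$. Since $\diam\gamma\ge2\eta r$, the
component of $\gamma\cap\overline{D(z_0,\eta r)}$ that contains $z_0$
reaches the boundary of this disc. A branch of the logarithm maps it onto
a continuum of diameter $\ell\in[\eta/2,4\eta]$ containing
$s_0=\log z_0$.

Apply Theorem~A to $F(s)=f(e^s)$. By (1.3), the Bang degree $\N(c\ell)$ is
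bounded in terms of $\{n_k\}$ and $\varepsilon$. Since
$C\ell\le\varepsilon/2$, the sector $s_0-C\ell+\Gamma_\sigma$ contains the
segment $s_0-\varepsilon+i[-\pi,\pi]$. The exponential maps this segment
onto the circle $|z|=e^{-\varepsilon}r$, and (1.5) becomes (1.6).

Finally, let $f$ be entire. For every large $r$, a path to infinity
contains an arc that crosses the annulus $r\le|z|\le2r$. By (1.6) with
$\varepsilon=\log2$, on this arc
$$
\max|f|\ge c\,M_f(r/2),
\eqno(4.3)
$$
where $c>0$ depends only on $\{n_k\}$. If $f$ is bounded on the path, it
is constant by Liouville's theorem. \hfill$\Box$

\bigskip\centerline{\sc \S5. Variations on Macintyre's theme}

\medskip\par\noindent{\bf 5.1 M\"untz's theorem on arbitrary arcs.}
Korevaar and Dixon \cite{KD}, \cite{Korevaar} asked whether (1.3) alone
prevents the powers $z^{n_k}$ from spanning the continuous functions on
an arc, and whether it does so uniformly with respect to the arc. Both
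answers are positive.

\medskip\par\noindent{\bf Corollary 5.1.1. }{\em Let $\{\lambda_k\}$ be a
sequence of distinct numbers whose non-zero members satisfy
$|\arg\lambda_k|\le\beta<\pi/2$ and $\sum1/|\lambda_k|<\infty$. For each
$j$ and each $\ell_0>0$ there is a constant $C$ such that
$$
|a_je^{\lambda_js_0}|\le C\,\|F\|_\gamma
$$
for all finite sums (1.4), all continua $\gamma$ with
$\diam\gamma\ge\ell_0$, and all $s_0\in\gamma$. Consequently, on every
continuum $\gamma$ the system $\{e^{\lambda_ks}\}$ is minimal and is not
complete in $C(\gamma)$.}

\medskip\par\noindent{\em Proof:} Passing to a smaller continuum through
$s_0$, we may assume that $\ell_0/2\le\ell\le\ell_0$. Fix $\theta$ as in
\S2, and apply Theorem~A with $\sigma=\theta$. Let $v=s_0-C\ell$ be the
vertex of the sector in (1.5). For some $a>0$ that depends only on the
sequence and on $\ell_0$, the function $e^{aw}F(v+w)$ is bounded by
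$C\|F\|_\gamma$ in $\Gamma_\theta$. Its exponents are
$\lambda_k'=\lambda_k+a$. Evaluating (2.3) at $\lambda_j'$, we get
$$
|a_je^{\lambda_jv}|\,|\lambda_j'\,b'(\lambda_j')|\le C\,\|F\|_\gamma\,.
$$
The Blaschke product over the whole sequence $\{\lambda'_k\}$ converges
and has simple zeros. So $|b'(\lambda_j')|$ is bounded from below
independently of $F$. This proves the estimate, and with it minimality.
Minimality of the system with one more exponent added gives
incompleteness. \hfill$\Box$

\medskip
To pass to the powers $z^{n_k}$, take the logarithm of a sub-arc that
avoids the origin.

\medskip\par\noindent{\bf 5.2 The divergent case.} When (1.3) fails,
Theorem~A still says how fast a function must grow in order to stay
bounded on a path.

\medskip\par\noindent{\bf Corollary 5.2.1. }{\em There is an absolute
constant $c>0$ such that every non-constant entire function (1.2) which is
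bounded on a path to infinity satisfies
$$
\sum_{n_k\le\log M_f(er)}\frac1{n_k}\ge c\log r-O(1),\qquad r\to\infty.
$$
}

\medskip\par\noindent{\em Proof:} Let $c,C$ be the constants of Theorem~A
for $\beta=0$ and $\sigma=\pi/4$. Denote the sum on the left by $\s$, and
put $\ell=\max(1,\s/c)$. Let $g$ be the part of (1.2) of degree at most
$\log M_f(er)$. By Cauchy's inequalities, $|f-g|\le2$ for $|z|\le r$.

We may assume that the path avoids the origin. Lift it to the plane of
$s=\log z$, and stop it at the first point $s_0$ with $\re s_0=\log r$. If
the diameter of the stopped path is less than $\ell$, then
$\ell\ge\log r-O(1)$, and we are done. Otherwise it contains an arc of
diameter $\ell$ ending at $s_0$. The exponents of $g(e^s)$ have
$\N(c\ell)\le1$. So (1.5), applied on the segment
$s_0-C\ell-\pi+i[-\pi,\pi]$, shows that $M_f(re^{-C\ell-\pi})$ is bounded
independently of $r$. As $f$ is non-constant, $C\ell\ge\log r-O(1)$.
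\hfill$\Box$

\medskip
In particular, the conclusion of P\'olya's theorem holds as soon as $f$
has finite lower order and $\sum_{n_k\le t}1/n_k=o(\log t)$.

\medskip\par\noindent{\bf 5.3 The MacLane class.} The class $\mathcal A$
consists of the non-constant analytic functions in $\mathbb D$ that have
asymptotic values, finite or infinite, at a dense set of points of the
circle. MacLane \cite{MacLane} proved that a non-constant $f$ belongs to
$\mathcal A$ if and only if, for every $\lambda\ge0$, the largest diameter
of the components of $\{|f|=\lambda\}\cap\{r<|z|<1\}$ tends to zero as
$r\to1$. Murai \cite{Murai} showed that $\mathcal A$ contains the series
with Hadamard gaps. Fej\'er gaps are enough.

\medskip\par\noindent{\bf Corollary 5.3.1. }{\em Every non-constant series
(1.2) that converges in $\mathbb D$ and satisfies (1.3) belongs to
$\mathcal A$.}

\medskip\par\noindent{\em Proof:} Suppose not. Then $|f|=\lambda$ on a
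sequence of arcs that tend to the circle and whose diameters do not tend
to zero. We rotate, pass to a subsequence and to sub-arcs, and take
logarithms. This gives a number $h>0$ and arcs $\gamma_j$ that join the
lines $\im s=\pm h$ within the strips $-\varepsilon_j\le\re s<0$, where
$\varepsilon_j\to0$.

Take $\beta=0$ and $\theta=\pi/6$. Choose $a>0$ so large that
$1/a+\sum1/(n_k+a)\le ch$, and apply Proposition~3.1 to the partial sums
of $e^{as}f(e^s)$. All points with $\re s\le-\varepsilon_j$ are free for
$\gamma_j$. Letting $j\to\infty$, we see that $f(e^s)$ is bounded in the
rectangle
$$
-h/4<\re s<0,\qquad|\im s|<h/4\,.
$$
Map this rectangle conformally onto $\mathbb D$. By Fatou's theorem, the
transplanted function belongs to $\mathcal A$. But the arcs $\gamma_j$
cross the rectangle and tend to its right side, which contradicts
MacLane's criterion. \hfill$\Box$

\medskip\par\noindent{\bf 5.4 Iteration of gap series.} Wang \cite{Wang}
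asked whether (1.3) rules out unbounded Fatou components. The usual
approach to such questions goes through the minimum modulus. Estimate
(4.3) makes this unnecessary.

\medskip\par\noindent{\bf Corollary 5.4.1. }{\em If a transcendental
entire function (1.2) satisfies (1.3), then every component of its Fatou
set is bounded.}

\medskip\par\noindent{\em Proof:} Let $U$ be an unbounded component. By
Baker's theorem \cite{Baker}, all Fatou components of $f$ are then simply
connected. Choose $R_0$ so large that $U$ meets $\{|z|\le R_0\}$ and that,
for $r\ge R_0$, $M_f(r)>r$ and $M_f(r)/r^2$ increases. Put
$R_{j+1}=M_f(R_j)$ and $K_j=2^j\max(4,32/c)$, with $c$ from (4.3). Let
$\gamma\subset U$ be a path joining $\{|z|\le R_0\}$ to
$\{|z|\ge K_0R_0\}$.

We claim that the image of $\gamma$ under the $j$-th iterate $f^j$ meets
both $\{|z|\le R_j\}$ and $\{|z|\ge K_jR_j\}$. Suppose this holds for $j$.
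Then $f^j(\gamma)$ crosses the annulus $K_jR_j/2\le|z|\le K_jR_j$. By
(4.3), it contains a point where
$$
|f|\ge c\,M_f(K_jR_j/4)\ge\frac{cK_j^2}{16}\,R_{j+1}\ge K_{j+1}R_{j+1}\,.
$$
It also contains a point where $|f|\le R_{j+1}$. The claim follows.

Fix a point $\zeta$ of the Julia set. Each $f^j$ maps $U$ into a simply
connected domain that omits $\zeta$. By Koebe's theorem, the hyperbolic
metric of such a domain is at least a constant times $|dz|/|z-\zeta|$.
Hence the ratios $|f^j(z)-\zeta|/|f^j(z')-\zeta|$, $z,z'\in\gamma$, are
bounded uniformly in $j$. This is impossible, since $K_j\to\infty$.
\hfill$\Box$

\end{document}
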